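\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{setting}{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\dv}{\operatorname{div}_\mu}
\newcommand{\Ns}{\mathcal{N}_\sigma}
\newcommand{\Hs}{\mathcal{H}_\sigma}
\newcommand{\sN}{\mathsf{N}}
\allowdisplaybreaks

\begin{document}

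\title[Boundary control of inverse square wells from measurable sets]{Null controllability of parabolic equations\\ with inverse square infinite potential wells\\ from measurable subsets of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study heat operators on a bounded $C^{1,1}$-domain with the potential $\si d^{-2}$, where $d$ is the distance to the boundary. We prove boundary null controllability for every $\si\leq\frac14$, with bounded controls supported in any prescribed subset of the lateral boundary of positive measure. There is no geometric condition, and the lower-order coefficients may depend on time. The cost for small times is at most $e^{C/T}$, which is the optimal rate, and $C$ depends on the control set only through its relative measure. In higher dimensions, null controllability was previously known for convex domains, controls on the whole boundary, and $-\frac34<\si<0$. The main step is a lower bound for the Neumann trace outside a set of small measure. It is obtained from a Carleman estimate with a boundary layer weight, together with the decay on average of a parabolic frequency function.
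\end{abstract}

\maketitle

\section{Introduction}

This article concerns the control of heat flows through a boundary on which the potential is critically singular. We work in the following generality:

\begin{setting}
The set $\Om\subseteq\R^n$, $n\geq1$, is bounded, open, and connected. Its boundary $\Ga$ is of class $C^{1,1}$, and $d_\Ga$ is the distance to $\Ga$. For $E\subseteq\R\times\Ga$, we write $|E|$ for its measure with respect to $dt\,dS$.
\end{setting}

The equation under study is
\begin{equation}\label{eq0}
-\pd_tv+\Delta_\si v+Y\cdot\nab v+Wv=0,\qquad \Delta_\si:=\Delta+\si d_\Ga^{-2},
\end{equation}
with $\si\leq\frac14$. We ask for which sets $E\subseteq(0,T)\times\Ga$ every initial state can be steered to zero at time $T$ by Dirichlet data supported in $E$. Enciso, Shao, and Vergara \cite{ESV} showed that $E=(0,T)\times\Ga$ has this property if $\Om$ is convex and $-\frac34<\si<0$. We will show that every $E$ of positive measure has it, for all $\Om$ and $\si$ as above.

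\subsection{Boundary asymptotics}

Write $\si=\ka(1-\ka)$, with $\ka\leq\frac12$. The equation $\phi''+\si r^{-2}\phi=0$ has the small solution $r^{1-\ka}$ and the large solution $r^\ka$. When $\si=\frac14$, the latter is replaced by $r^{1/2}\log\frac1r$. The boundary data for \eqref{eq0} are the coefficients of these two profiles.

\begin{definition}\label{D.traces}
Let
\[
\Theta(r):=\begin{cases}r^{2\ka-1}&\si<\frac14,\\ \log\frac1r&\si=\frac14,\end{cases}
\qquad
c_\si:=\begin{cases}1-2\ka&\si<\frac14,\\ 1&\si=\frac14.\end{cases}
\]
\begin{itemize}
\item The Dirichlet trace of $v$, and the Neumann trace of a function $u$ with zero Dirichlet trace, are
\[
\mc D_\si v:=\frac{v}{d_\Ga^{1-\ka}\Theta(d_\Ga)}\Big|_{d_\Ga\searrow0},\qquad \Ns u:=c_\si\,d_\Ga^{\ka-1}u\big|_{d_\Ga\searrow0}.
\]
\item The energy space $\Hs$ consists of the functions $u=d_\Ga^{1-\ka}g$ with
\[
\|u\|_{\Hs}^2:=\int_\Om d_\Ga^{2-2\ka}(g^2+|\nab g|^2)<\infty.
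\]
Its dual is $\Hs^*\supseteq L^2(\Om)$.
\end{itemize}
\end{definition}

\begin{remark}
For $\si<\frac14$, one has $\Hs=H^1_0(\Om)$ and $\Hs^*=H^{-1}(\Om)$, and the traces are those of \cite{ESV}; see Remark \ref{R.space} and Proposition \ref{P.trace}.
\end{remark}

\subsection{Motivation}

In one dimension, null controllability from the singular endpoint was proved by spectral methods, by Gueye \cite{Gueye} for a related degenerate equation and by Biccari \cite{Biccari} for the potential $\si x^{-2}$. In higher dimensions, Biccari and Zuazua \cite{BZ} obtained null controllability from an interior open set. The first boundary result was that of \cite{ESV}, described above.

Shao and Vergara \cite{SV} then proved \emph{approximate} controllability from any nonempty open subset of a $C^2$-boundary, for $-\frac34<\si<\frac14$. They left three questions about null controllability open:
\begin{enumerate}
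\item Can the convexity of $\Om$ be dropped?
\item Can the control be localized?
\item Does the result hold for $0<\si<\frac14$?
\end{enumerate}
We answer all three affirmatively. We also treat $\si=\frac14$ and $\si\leq-\frac34$, which lie outside the frameworks of \cite{ESV,SV}.

The natural scope for the second question is suggested by the case $\si=0$. Apraiz, Escauriaza, Wang, and Zhang \cite{AEWZ} proved that the heat equation is observable from lateral sets of positive measure, provided $\Ga$ is locally analytic. Chen, Liu, and Liu \cite{CLL} recently obtained an $L^2$-version for $C^{1,1}$-boundaries, using an elliptic estimate of Burq and Zuily \cite{BuZ}. Both proofs use that the equation is autonomous. For bounded potentials depending on space and time, observability from measurable sets is the subject of the recent preprints \cite{WZ,Zhu}. Our concern is the potential $\si d_\Ga^{-2}$, which is not of lower order and which changes the quantity being observed.

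\subsection{Boundary controllability and observability}

Fix $\si\leq\frac14$ and $M>0$. All coefficients below are real measurable functions of $(t,x)$.

\begin{problem}[C]
Assume $|Y|+d_\Ga|\nab\cdot Y|+d_\Ga|W|\leq M$. For $v_0\in\Hs^*$ and $f\in L^1((0,T)\times\Ga)$, find a solution $v$ of \eqref{eq0} on $(0,T)\times\Om$ with
\[
v(0)=v_0,\qquad \mc D_\si v=f.
\]
\end{problem}

These coefficients include those of \cite{ESV,SV}. As in those papers, solutions are defined by transposition; see Section \ref{S.weak}. Our main result is the following:

\begin{theorem}\label{T.control}
Let $\si\leq\frac14$ and $\eta>0$. There is a constant $C$, depending only on $\Om,\si,M,\eta$, with the following property. Let $T>0$, and let $E\subseteq(0,T)\times\Ga$ be measurable, with $|E|\geq\eta T$. Then, for every $v_0\in\Hs^*$, there is a control $f$ vanishing outside $E$ such that the solution of Problem (C) satisfies $v(T)=0$, and
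\[
\|f\|_{L^\infty}\leq e^{C(T+1/T)}\|v_0\|_{\Hs^*}.
\]
The rate $e^{C/T}$ as $T\searrow0$ is optimal, even for $E=(0,T)\times\Ga$.
\end{theorem}

Theorem \ref{T.control} follows by duality from an estimate for the adjoint equation.

\begin{problem}[O]
Assume $|X|+d_\Ga|V|\leq M$. For $u_T\in L^2(\Om)$, find a function $u\in C^0([0,T];L^2(\Om))\cap L^2((0,T);\Hs)$ with
\[
\pd_tu+\Delta_\si u+X\cdot\nab u+Vu=0,\qquad u(T)=u_T.
\]
\end{problem}

\begin{theorem}\label{T.obs}
Let $\si\leq\frac14$ and $\eta>0$. There is a constant $C$, depending only on $\Om,\si,M,\eta$, such that for all $T>0$, every solution of Problem (O) satisfies
\begin{equation}\label{obs}
\big|\big\{(t,x)\in(0,T)\times\Ga:\ |\Ns u(t,x)|<e^{-C(T+1/T)}\|u(0)\|_{\Hs}\big\}\big|\leq\eta T.
\end{equation}
\end{theorem}

\subsection{Boundary Remez inequality}

The core of the paper is the case of Theorem \ref{T.obs} in which the total decay of the solution is known. We state it here in terms of $u$; the version we prove is the equivalent Theorem \ref{T.remez}.

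\begin{theorem}[Remez inequality]\label{T.remez0}
Let $T\leq1$, $\Lambda\geq1/T$, and $\eta>0$. Suppose $u$ solves Problem (O), with $e^{-\Lambda}\leq\|u(t)\|_{L^2(\Om)}\leq1$ on $[0,T]$. Then $|\Ns u|\geq e^{-C\Lambda}$ outside a subset of $(0,T)\times\Ga$ of measure at most $\eta T$, where $C=C(\Om,\si,M,\eta)$.
\end{theorem}

In \cite{ESV}, a single Carleman weight, built from $d_\Ga^{1+2\ka}$, has to both control the interior and detect the Neumann trace. This is the origin of the restrictions there. We separate the two tasks.

First, we divide the solution by $d_\Ga^{1-\ka}$, as is customary for Hardy potentials (see, e.g., \cite{FMT}). We divide also by a bounded positive multiplier, which removes the terms of size $d_\Ga^{-1}$; compare \cite{LBM} for bounded potentials. The quotient $w$ solves a degenerate equation and is continuous up to $\Ga$, where it is comparable to $\Ns u$. A Carleman estimate of Fursikov--Imanuvilov type \cite{FI}, with the weight flattened in a thin layer along $\Ga$, shows that $w(t)$ is not too small in any given ball, for most $t$.

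Second, we pass from balls to boundary points. We use Poon's frequency function \cite{Poon}, in the commutator form found in \cite{BP}. See \cite{BG} for frequency functions with the weights $x_n^a$, $|a|<1$, and \cite{HJ} for nodal sets of parabolic equations with rough coefficients. The guiding idea is due to Logunov \cite{Log} and Logunov--Malinnikova \cite{LM} in the elliptic case: by uniqueness for the Cauchy problem, a large frequency must drop somewhere along a hypersurface when the scale decreases.

Their recursion over cubes does not apply directly here. Our frequency $N$ is monotone only up to a small power of the scale, and at time scale $s$ it sees distances of order $\sqrt{Ns}$, so the relevant boxes change shape with $N$. We show instead, by a covering argument, that the \emph{average} of $N$ over boundary points decays like a power of the scale, until it is of order one (Proposition \ref{P.average}). At that scale, a compactness argument compares $w$ with its trace.

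\subsection{Further discussions}

The range of $\si$ is the whole range in which the energy theory exists. For $\si>\frac14$, the form of $-\Delta_\si$ is unbounded from below, and positive solutions blow up instantaneously \cite{CM}. The class of sets $E$ cannot be enlarged either, since a control supported in a null set is zero.

For $\si\leq-\frac34$, the profile $d_\Ga^\ka$ is not in $L^2(\Om)$. The controlled solution is still locally square integrable, and it attains its boundary data (Proposition \ref{P.weak}). At the other end, the cost of control was shown in \cite{Biccari} to blow up as $\si\nearrow\frac14$. This is consistent with Theorem \ref{T.control}: the factor $c_\si$ tends to zero in that limit, whereas at $\si=\frac14$ the Dirichlet trace is normalized with a logarithm.

We do not treat boundaries rougher than $C^{1,1}$. Also, because of the compactness argument, the dependence of $C$ on $\eta$ is not explicit.

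\subsection{Organization of the paper}

Section \ref{S.carleman} contains the reduction to $w$ and the Carleman estimate. Section \ref{S.remez} proves the Remez inequality. Theorem \ref{T.obs} is deduced in Section \ref{S.obs}, and Theorem \ref{T.control} in Section \ref{S.control}.

\section{The Carleman estimate}\label{S.carleman}

Unless stated otherwise, positive constants $C,c$ depend only on $\Om,\si,M$.

\begin{setting}[Boundary defining function]
Fix a small $d_0>0$ and $y\in C^{1,1}(\bar\Om)$, with $y=d_\Ga$ where $d_\Ga\leq d_0$, and $d_0<y\leq\frac12$ elsewhere. Set
\begin{gather*}
a:=2-2\ka\geq1,\qquad m:=n+a,\qquad d\mu:=y^a\,dx\ \text{ on }\Om,\\
\dv Z:=y^{-a}\nab\cdot(y^aZ),\qquad L:=\dv\nab.
\end{gather*}
The norm and inner product of $L^2_\mu:=L^2(\Om,\mu)$ are written $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.
\end{setting}

\subsection{Weighted inequalities}

Let $H^1_\mu$ be the space of $\phi\in H^1_{\rm loc}(\Om)$ with $\phi,\nab\phi\in L^2_\mu$, so that $\Hs=y^{a/2}H^1_\mu$. Since
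\begin{equation}\label{Theta}
\Theta'(r)=-c_\si r^{-a},\qquad \Theta(0+)=\infty,
\end{equation}
the compactly supported cutoffs $\zeta_R:=(1-\Theta(y)/R)_+$ satisfy $\|\nab\zeta_R\|^2\leq C/R$ for large $R$. By truncation, it follows that $C_c^\infty(\Om)$ is dense in $H^1_\mu$. Hence $L$ is self-adjoint on $\mathfrak D(L):=\{\phi\in H^1_\mu:L\phi\in L^2_\mu\}$, with no boundary condition, and $\langle-L\phi,\phi\rangle=\|\nab\phi\|^2$. Multiplication by $\chi\in C^{1,1}(\bar\Om)$ preserves $\mathfrak D(L)$ whenever $L\chi$ is bounded.

\begin{lemma}\label{L.hardy}
Let $Z$ be a Lipschitz vector field on $\bar\Om$. For $\phi\in H^1_\mu$,
\begin{gather}
\label{hardy}\|y^{-1/2}\phi\|^2\leq C\|\phi\|(\|\nab\phi\|+\|\phi\|),\\
\label{ibp}2\langle\phi,Z\cdot\nab\phi\rangle=-\int(\dv Z)\,\phi^2\,d\mu.
\end{gather}
For $\phi\in\mathfrak D(L)$,
\begin{gather}
\label{hardy1}\|y^{-1/2}\nab\phi\|^2\leq C\|\nab\phi\|(\|L\phi\|+\|\nab\phi\|),\\
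\label{rellich}\langle L\phi,Z\cdot\nab\phi\rangle=\int\big[\tfrac12(\dv Z)|\nab\phi|^2-\nab Z(\nab\phi,\nab\phi)\big]\,d\mu.
\end{gather}
Moreover, for $\phi\in\mathfrak D(L)$, any number $\tau\geq1$, and any bounded function $\omega\geq0$,
\begin{equation}\label{lot}
\big\|y^{-1/4}(|\nab\phi|+\omega|\phi|)+y^{-1/2}|\phi|\big\|^2\leq C\tau^{-3/2}\big(\|L\phi\|^2+\|\omega^2\phi\|^2+\tau^4\|\phi\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
For $\phi\in C_c^\infty(\Om)$, the identity \eqref{ibp} is clear. It gives \eqref{hardy} when $Z=\nab y$, since $Ly\geq y^{-1}-C$. Both statements extend by density, as $|\dv Z|\lesssim y^{-1}$.

Since $\mathfrak D(L)\subseteq H^2_{\rm loc}(\Om)$, the identity \eqref{rellich} holds if $Z$ has compact support in $\Om$. If we cut off a general $Z$ in the layer $\{\de<y<2\de\}$, then the terms containing the gradient of the cutoff are at most
\begin{equation}\label{cuterr}
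C\de^{-1}\int_{\{y<2\de\}}|Z||\nab\phi|^2\,d\mu.
\end{equation}
This tends to zero with $\de$ when $|Z|\lesssim y$. Thus \eqref{rellich} holds for $Z=\frac{y}{y+h}\nab y$, $h>0$. For this field, the integrand in \eqref{rellich} is at least
\[
\frac12\Big[\frac{a}{y+h}-\frac{h}{(y+h)^2}\Big]|\nab y|^2|\nab\phi|^2-C|\nab\phi|^2\geq\Big[\frac{y|\nab y|^2}{2(y+h)^2}-C\Big]|\nab\phi|^2.
\]
Letting $h\searrow0$ gives \eqref{hardy1}. In turn, \eqref{hardy1} shows that \eqref{cuterr} tends to zero for every $Z$, which proves \eqref{rellich}.

Finally, let $B^2$ denote the sum in parentheses on the right of \eqref{lot}. Then $\|\phi\|\leq\tau^{-2}B$ and $\|\nab\phi\|\leq\tau^{-1}B$, so that
\[
\|y^{-1/2}\phi\|\leq C\tau^{-3/2}B,\qquad\|y^{-1/2}\nab\phi\|\leq C\tau^{-1/2}B.
\]
Now use $\|y^{-1/4}\nab\phi\|^2\leq\|\nab\phi\|\|y^{-1/2}\nab\phi\|$ and $\|y^{-1/4}\omega\phi\|^2\leq\|\omega^2\phi\|\|y^{-1/2}\phi\|$.
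\end{proof}

\begin{remark}\label{R.space}
If $a>1$, then \eqref{ibp}, with $Z=y^{-1}\nab y$ and $\phi\in C_c^\infty(\Om)$, gives $\|y^{-1}\phi\|\leq C\|\phi\|_{H^1_\mu}$. Together with the classical Hardy inequality, this shows that $\Hs=H^1_0(\Om)$ for $\si<\frac14$.
\end{remark}

\subsection{The reduced equation}

Put $g(t):=y^{-a/2}u(T-t)$, reverse time in $X,V$, and extend these coefficients by zero to all times. As $\frac a2(\frac a2-1)=-\si$, Problem (O) becomes the case $G=0$ of
\begin{equation}\label{geq}
\pd_tg=Lg+X\cdot\nab g+V_y\,g+G,
\end{equation}
where
\[
V_y:=V+\tfrac a2y^{-1}(\Delta y+X\cdot\nab y)+\si(d_\Ga^{-2}-y^{-2}|\nab y|^2),\qquad y|V_y|\leq C.
\]
By \eqref{hardy}, the associated form is bounded on $H^1_\mu$, and it is coercive up to a multiple of $\|\cdot\|^2$. Hence, if $g(0)\in L^2_\mu$ and $yG$ is bounded, Lions's theorem gives a unique solution, continuous in $L^2_\mu$, with
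\begin{equation}\label{energy}
\|g(t)\|^2+\int_0^t\|\nab g\|^2\leq Ce^{Ct}\Big(\|g(0)\|^2+\int_0^t\|y^{1/2}G\|^2\Big),\qquad t\geq0.
\end{equation}
In particular, Problem (O) is well-posed. This argument and the next lemma use only the bound $|X|+y|V_y|\leq C$. We write $[\,\cdot\,]_{3/4}$ for the H\"older seminorm of order $\frac34$ in the parabolic distance.

\begin{lemma}\label{L.reg}
There is $r_0>0$ such that the following holds. Let $x_0\in\Ga$ and $r\leq r_0$, and let $g$ be a finite energy solution of \eqref{geq} in $Q_r:=(t_0-r^2,t_0+r^2)\times(\Om\cap B_r(x_0))$. Then, on $Q_{r/2}$,
\begin{equation}\label{reg}
|g|+r^{3/4}\big([g]_{3/4}+y^{1/4}|\nab g|\big)\leq C\Big(r^{-m-2}\iint_{Q_r}g^2\,d\mu\,dt\Big)^{1/2}+Cr\|yG\|_{L^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Use the $C^{1,1}$-coordinates $(x',y)$, where $x'$ is the projection onto the tangent plane at $x_0$. Up to a bounded drift, $L$ becomes $y^{-a}\pd_i(y^aA^{ij}\pd_j)$, with $A$ symmetric, Lipschitz, and uniformly elliptic. If $yh$ is bounded, then so is $\hat h:=y^{-a}\int_0^yh(t,x',\xi)\,\xi^a\,d\xi$, and we have
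\[
V_yg+G=y^{-a}\pd_y\big[y^a(\hat V_yg+\hat G)\big]-\hat V_y\pd_yg.
\]
After rescaling to $r=1$, the function $g$ is therefore a weak solution of the conormal problem for
\[
y^a\pd_tg-\pd_i\big[y^a(A^{ij}\pd_jg+\Phi^i)\big]=y^a\Phi_0,\qquad|\Phi|\leq C(|g|+r\|yG\|_{L^\infty}),\quad|\Phi_0|\leq C|\nab g|.
\]
We use three local results for this problem, valid for all $a>-1$. The $L^p$-spaces are taken with the weight $y^a$. Each conclusion holds on a smaller half-cylinder, with the corresponding estimate. Let $2\leq p<q<\infty$, with $\frac1p-\frac1q\leq\frac1{m+3}$.
\begin{itemize}
\item If $g,\nab g,\Phi,\Phi_0\in L^p$, then $g\in L^q$ \cite[Lemma 3.1]{DP}.
\item If in addition $\Phi\in L^q$, then $\nab g\in L^q$ \cite[Corollary 2.3]{DP}.
\item If $\Phi,\Phi_0\in L^p$ with $p\geq4(m+3)$, then $g$ is $\frac34$-H\"older continuous up to $\{y=0\}$ \cite[Theorem 1.1]{AFV}. (If $n=1$, add a dummy variable.)
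\end{itemize}
Start from Caccioppoli's inequality, apply the first two results finitely many times, and then apply the third. This bounds $|g|$ and $[g]_{3/4}$. Lastly, in the original variables, the interior gradient estimate on a cylinder of radius $y/4$ gives
\[
|\nab g|\leq C\big(y^{-1}\operatorname{osc}g+\sup|g|+\|yG\|_{L^\infty}\big),
\]
which bounds the remaining term in \eqref{reg}.
\end{proof}

When $G=0$, combining \eqref{energy} and \eqref{reg} with interior estimates yields
\begin{equation}\label{smooth}
\sup_\Om\big(|g(t)|+y^{1/4}|\nab g(t)|\big)+\|g(t)\|_{H^1_\mu}\leq C\de^{-m}\|g(t-\de)\|,\qquad0<\de\leq\min(t,1).
\end{equation}

If $a=1$, then $V_yg$ need not lie in $L^2_\mu$, so we remove this term. Let $k$ solve $\pd_tk=Lk+V_y$ for $t>0$, with $k=0$ for $t\leq0$. By \eqref{energy}, Lemma \ref{L.reg}, and interior estimates,
\[
|k|+[k]_{3/4}+y^{1/4}|\nab k|\leq C\quad\text{on }[0,2]\times\Om.
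\]

\begin{definition}
A \emph{reduced solution} is a function $w=e^{-k}g$ on $[0,2]\times\Om$, where $g$ solves \eqref{geq} with $G=0$.
\end{definition}

Reduced solutions again satisfy \eqref{reg} and \eqref{smooth}, so they are continuous up to $\Ga$ for $t>0$. They solve $\pd_tw=Lw+(X+2\nab k)\cdot\nab w+(|\nab k|^2+X\cdot\nab k)w$, whence
\begin{equation}\label{weq}
|(\pd_t-L)w|\leq C\big(y^{-1/4}|\nab w|+y^{-1/2}|w|\big).
\end{equation}
By \eqref{smooth}, the right-hand side is locally bounded in $L^2_\mu$ for $t>0$. Since $L$ is self-adjoint, $w$ lies in $H^1(I;L^2_\mu)\cap L^2(I;\mathfrak D(L))$ for each compact interval $I\subseteq(0,2]$.

We will use the following Davies--Gaffney estimate. It is important for Section \ref{S.remez} that the number $\frac23$ in it is less than one.

\begin{lemma}\label{L.gaffney}
For a reduced solution $w$ and a nonempty closed $S\subseteq\bar\Om$, let
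\[
U(t,S,s):=\int e^{-\operatorname{dist}(x,S)^2/(4s)}\,w(t)^2\,d\mu.
\]
There is $C_0$ such that $U(t,S,s)\leq e^{C_0\de}\,U(t-\de,S,s+\frac23\de)$ for all $s>0$ and $0\leq\de\leq t$. In particular, $e^{-C_0t}\|w(t)\|^2$ is nonincreasing.
\end{lemma}

\begin{proof}
Let $\Psi:=-\operatorname{dist}(x,S)^2/(8\varsigma(t))$, where $\varsigma'=-\frac23$, and let $\phi:=e^\Psi w$. Then $\pd_t\Psi+\frac43|\nab\Psi|^2\leq0$. By \eqref{weq} and then \eqref{hardy},
\begin{align*}
\tfrac12\pd_t\|\phi\|^2&\leq\int(\pd_t\Psi+|\nab\Psi|^2)\phi^2\,d\mu-\|\nab\phi\|^2\\
&\qquad+C\|y^{-1/4}\phi\|\big(\|\nab\phi\|+\|\phi\nab\Psi\|+\|y^{-1/4}\phi\|\big)\\
&\leq\int\big(\pd_t\Psi+\tfrac43|\nab\Psi|^2+C\big)\phi^2\,d\mu\leq C\|\phi\|^2.\qedhere
\end{align*}
\end{proof}

\subsection{The global Carleman estimate}

Fix an open ball $\mc O\Subset\Om$. Constants in this subsection may depend on $\mc O$. Choose $\psi\in C^{1,1}(\bar\Om)$ that is positive in $\Om$, equals $y$ near $\Ga$, and has no critical points outside $\mc O$. This is the construction of \cite[Lemma 1.1]{FI}: away from $\Ga$, perturb $y$ so that it has finitely many critical points, and move these into $\mc O$ by a compactly supported diffeomorphism of $\Om$.

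For $0<t<\ell\leq1$ and $\la,b\geq1$, define
\begin{equation}\label{weight}
\tau(t):=\frac\la t+\frac\la{\ell-t},\qquad F:=\tau\Big(\frac{e^{b\psi}}b-\beta\Big)-\sqrt\tau\,\log(1+\sqrt\tau\,\psi),
\end{equation}
where $\beta:=1+b^{-1}e^{b\max\psi}$. The last term in $F$ makes $\nab F$ vanish on $\Ga$, so that $LF$ is bounded at each time. For fixed $b$, we have $-C\tau\leq F\leq-\tau$.

\begin{theorem}\label{T.carleman}
There exist $b,\la_0,C$ such that for all $\ell\leq1$, all $\la\geq\la_0$, and all $w\in H^1((0,\ell);L^2_\mu)\cap L^2((0,\ell);\mathfrak D(L))$, the function $\phi:=e^Fw$ satisfies
\[
\int_0^\ell\big(\tau^{-1}\|L\phi\|^2+\tau^3\|\phi\|^2\big)\,dt\leq C\int_0^\ell\Big(\|e^F(\pd_t-L)w\|^2+\tau^3\int_{\mc O}\phi^2\,d\mu\Big)dt.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: The conjugate identity.} Let primes denote derivatives in the variable $\psi$. Then $\nab F=p\nab\psi$, where
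\[
p=\tau(e^{b\psi}-1)+\frac{\tau^{3/2}\psi}{1+\sqrt\tau\psi},\qquad p'=\tau be^{b\psi}+\frac{\tau^{3/2}}{(1+\sqrt\tau\psi)^2}\geq bp.
\]
Set $h:=(p'+ap/\psi)|\nab\psi|^2+b_0p$ and $h_0:=h-LF$. The constant $b_0$ plays the role of the parameter $z$ in \cite{ESV,SV}. As $\psi=y$ near $\Ga$, we have $h_0=(b_0+O(1))p$, uniformly in $b$ and $\tau$. Fix $b_0$, and then $b$, so that
\begin{equation}\label{bchoice}
(1+2|\nab^2\psi|)\,p\leq h_0\leq2b_0p\ \text{ on }\Om,\qquad b|\nab\psi|^2\geq4b_0\ \text{ on }\Om\setminus\mc O.
\end{equation}
With $\mc V:=|\nab F|^2+\pd_tF$, we have $e^F(\pd_t-L)w=S\phi+A\phi-h_0\phi$, where
\[
S\phi:=-L\phi-\mc V\phi,\qquad A\phi:=\pd_t\phi+2\nab F\cdot\nab\phi+h\phi.
\]
We integrate by parts, using \eqref{ibp} and \eqref{rellich}. There are no terms at $t=0,\ell$, because $F\leq-\tau$. The result is
\begin{align}\label{cross}
\int_0^\ell\langle S\phi,A\phi\rangle\,dt&=\iint\big[2\nab^2F(\nab\phi,\nab\phi)+h_0|\nab\phi|^2+\phi\,\nab h\cdot\nab\phi\big]\,d\mu\,dt\\
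\notag&\qquad+\iint\big[\tfrac12\pd_t\mc V+\nab F\cdot\nab\mc V-h_0\mc V\big]\phi^2\,d\mu\,dt.
\end{align}

\emph{Step 2: First-order terms.} Write $D_\psi:=\nab\psi\cdot\nab$. By \eqref{bchoice},
\[
2\nab^2F(\nab\phi,\nab\phi)+h_0|\nab\phi|^2\geq2p'(D_\psi\phi)^2+p|\nab\phi|^2.
\]
The formula for $p$ gives $|p''|+|(p/\psi)'|\leq C\sqrt\tau\,p'$. The gradient of $|\nab\psi|^2$ is supported away from $\Ga$, where $p'+p/\psi\leq Cp$. Hence
\[
|\nab h\cdot\nab\phi|\leq C\sqrt\tau\,p'|D_\psi\phi|+Cp|\nab\phi|.
\]
Since $p'\leq C\tau^{3/2}$, the first integrand in \eqref{cross} is at least $p'(D_\psi\phi)^2-C\tau^{5/2}\phi^2$.

\emph{Step 3: Zero-order terms.} We have $|\pd_t\tau|\leq\tau^2/\la$ and $|\pd_t^2\tau|\leq2\tau^3/\la^2$. Also, $\pd_\tau F$, $\pd_\tau p$, and $\tau\pd_\tau^2F$ are bounded. Thus the second bracket in \eqref{cross} equals
\[
2\nab^2F(\nab F,\nab F)-h_0|\nab F|^2+O(\tau^3/\la)\geq2p'p^2|\nab\psi|^4-4b_0p^3|\nab\psi|^2-C\tau^3/\la.
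\]
By \eqref{bchoice}, this is at least $c\,p'p^2-C\tau^3/\la-C\tau^3\mathbf 1_{\mc O}$.

\emph{Step 4: The boundary layer.} Let $\de:=\tau^{-3/4}$, which is small since $\tau\geq4\la$. Considering $\psi\leq\tau^{-1/2}$ and $\psi\geq\tau^{-1/2}$ separately, we find
\[
p'p^2\geq\tfrac1{16}\tau^3\ \text{ on }\{y\geq\de\},\qquad p'\geq\tfrac19\tau^{3/2}\ \text{ on }\{y\leq2\de\}.
\]
Let $\zeta$ be a cutoff equal to $1$ for $y\leq\de$ and to $0$ for $y\geq2\de$. Since $\dv(y\nab y)\geq1$ near $\Ga$, the identity \eqref{ibp} gives $\|\zeta\phi\|\leq2\|yD_\psi(\zeta\phi)\|$. Therefore
\begin{align*}
\tau^3\|\phi\|^2&\leq C\tau^3\de^2\int_{\{y<2\de\}}(D_\psi\phi)^2\,d\mu+C\tau^3\int_{\{y>\de\}}\phi^2\,d\mu\\
&\leq C\int\big[p'(D_\psi\phi)^2+p'p^2\phi^2\big]\,d\mu.
\end{align*}
For large $\la$, the quantity \eqref{cross} is then at least $\int_0^\ell\tau^3\big(c\|\phi\|^2-C\int_{\mc O}\phi^2\,d\mu\big)dt$. We conclude by using
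\begin{gather*}
\|S\phi\|^2+2\langle S\phi,A\phi\rangle\leq2\|e^F(\pd_t-L)w\|^2+C\tau^2\|\phi\|^2,\\
\|L\phi\|^2\leq2\|S\phi\|^2+C\tau^4\|\phi\|^2.\qedhere
\end{gather*}
\end{proof}

\begin{corollary}\label{C.interior}
For any reduced solution $w$, and for $0<t<t+\ell\leq1$,
\[
\|w(t+\ell)\|^2\leq e^{C/\ell}\max_{t\leq t'\leq t+\ell}\int_{\mc O}w(t')^2\,d\mu.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{T.carleman} after a translation in time. By \eqref{weq} and \eqref{lot}, with $\omega=|\nab F|\leq C\tau$,
\[
\|e^F(\pd_t-L)w\|^2\leq C\tau^{-1/2}\big(\tau^{-1}\|L\phi\|^2+\tau^3\|\phi\|^2\big).
\]
This term is absorbed for a fixed large $\la$. Now $\tau^3e^{2F}$ is bounded, and $F\geq-C/\ell$ on the middle third of the interval. The claim follows from Lemma \ref{L.gaffney}.
\end{proof}

\subsection{Local lower bounds at most times}

We now consider reduced solutions $w$, intervals $I\subseteq[0,1]$, and numbers $\Lambda$ such that
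\begin{equation}\label{normal}
\Lambda\geq|I|^{-1},\qquad e^{-\Lambda}\leq\|w(t)\|^2\leq1\quad\text{for all }t\in I.
\end{equation}

\begin{lemma}\label{L.times}
Let $x_*\in\Ga$ and $\varrho,\eta>0$. There is $C$, depending also on $x_*,\varrho,\eta$, such that \eqref{normal} implies $\int_{B_\varrho(x_*)}w(t)^2\,d\mu\geq e^{-C\Lambda}$ for all $t\in I$ outside a set of measure at most $\eta|I|$.
\end{lemma}

\begin{proof}
Take $\mc O\Subset\Om\cap B_{\varrho/2}(x_*)$. Let $I'\subseteq I$ be an interval of length $\ell\leq1/\Lambda$. By Corollary \ref{C.interior}, its second half contains a time $t'$ with $\int_{\mc O}w(t')^2\,d\mu\geq e^{-C/\ell}$. For $t\in I'$ with $t<t'$, Lemma \ref{L.gaffney} gives
\[
e^{-C/\ell}\leq U(t',\bar{\mc O},t'-t)\leq C\int_{B_\varrho(x_*)}w(t)^2\,d\mu+Ce^{-\varrho^2/(32(t'-t))}.
\]
The last term is absorbed if $t'-t\leq2\ell/J$, for a large fixed integer $J$. So, if $I'$ is divided into $J$ equal parts, then $\int_{B_\varrho(x_*)}w(t)^2\,d\mu\geq e^{-C'/\ell}$ throughout one of them.

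Partition $I$ into intervals of length between $1/(2\Lambda)$ and $1/\Lambda$. Apply the above to each of them, then to each of the $J-1$ remaining parts, and so on. After $j$ rounds, the lower bound $e^{-2C'J^j\Lambda}$ holds outside a set of measure $(1-1/J)^j|I|$.
\end{proof}

\section{The Remez inequality}\label{S.remez}

This section proves the following form of Theorem \ref{T.remez0}.

\begin{theorem}\label{T.remez}
For each $\eta>0$, there is $C_\eta$ such that \eqref{normal} implies
\[
\big|\big\{(t,x)\in I\times\Ga:\ w(t,x)^2<e^{-C_\eta\Lambda}\big\}\big|\leq\eta|I|.
\]
\end{theorem}

\subsection{Construction of adapted distance functions}

We first modify $|x-x_0|^2$ so that its gradient is tangent to $\Ga$.

\begin{lemma}\label{L.rho}
After decreasing $r_0$, there is for each $x_0\in\Ga$ a $C^{1,1}$-function $\rho$ on $\bar\Om\cap B_{r_0}(x_0)$ such that, with $r:=|x-x_0|$ and uniformly in $x_0$,
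\begin{align*}
\rho&=r^2+O(r^3),&\nab\rho&=2(x-x_0)+O(r^2),\\
\nab^2\rho&=2\operatorname{Id}+O(r),&\nab\rho\cdot\nab y&=2y+O(ry).
\end{align*}
Both $\rho$ and $\nab\rho$ depend continuously on $x_0$.
\end{lemma}

\begin{proof}
Extend $y$ across $\Ga$ as the signed distance, and let $e:=(x-x_0)\cdot\nab y-y$. Then $e(x_0)=0$ and $|\nab e|\leq Cr$. The mollification $e_h$ of $e$ at scale $h\leq r$ satisfies
\[
|e_h|\leq Cr^2,\qquad|e_h-e|\leq Crh,\qquad|\nab_{x,h}e_h|\leq Cr,\qquad|\nab^2_{x,h}e_h|\leq Cr/h.
\]
Put $\tilde e(x):=e_{y(x)}(x)$ and $\rho:=r^2-2y\tilde e$. As $y\leq r$, the first three claims follow. For the last, note that $\nab\rho\cdot\nab y=2y+2(e-\tilde e)-2y\nab\tilde e\cdot\nab y$.
\end{proof}

\subsection{The frequency function}

We localize near one of the times provided by Lemma \ref{L.times}.

\begin{setting}[Localization]
Let $\ep>0$ be small, and let $K$ be large depending on $\ep$. Set $\varrho:=\ep^2$ and $s_0:=\varrho^2/K$. Let $x_*\in\Ga$ and $[t_*-100s_0,t_*+100s_0]\subseteq[0,1]$. Let $w$ be a reduced solution with $\|w(t)\|\leq1$ on this interval, and with
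\begin{equation}\label{local}
\int_{B_\varrho(x_*)}w(t_*)^2\,d\mu\geq e^{-K}.
\end{equation}
For $\theta>0$, set $\mc Q_\theta:=\{(t,x)\in\R\times\Ga:|t-t_*|\leq\theta s_0,\ |x-x_*|\leq\theta\varrho\}$.
\end{setting}

The value of $\ep$ is fixed in Proposition \ref{P.average}. Until then, constants are independent of both $\ep$ and $K$, unless indicated.

Given $z=(t_0,x_0)\in\mc Q_3$, take $\rho$ from Lemma \ref{L.rho}. We may assume $0.9r^2\leq\rho\leq1.1r^2$. Let $\chi:=\chi_0(\rho/\ep^2)$, where $0\leq\chi_0\leq1$ is a fixed smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Thus $\chi=1$ for $r\leq\ep$, and $\chi=0$ for $r\geq2\ep$. Define
\[
Z:=\tfrac14\nab\rho,\qquad q:=\tfrac18\rho-\tfrac1{64}|\nab\rho|^2=\tfrac1{16}r^2+O(r^3).
\]
On the support of $\chi$, Lemma \ref{L.rho} gives
\begin{equation}\label{Zq}
\begin{gathered}
\nab Z=\tfrac12\operatorname{Id}+O(\ep),\qquad\dv Z=\tfrac m2+O(\ep),\\
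|Z|^2=(4+O(\ep))q,\qquad Z\cdot\nab q=(1+O(\ep))q,\qquad|\nab q|^2\leq Cq.
\end{gathered}
\end{equation}

\begin{definition}
For $0<s\leq40s_0$, let $\phi(s):=e^{-\rho/(8s)}\chi\,w(t_0-s)$ and $\omega:=\sqrt q/s$. The mass, energy, and frequency at $z$ are
\[
H(z,s):=\|\phi\|^2,\qquad D(z,s):=\|\nab\phi\|^2+\|\omega\phi\|^2,\qquad N(z,s):=\frac{sD(z,s)}{H(z,s)}.
\]
\end{definition}

\begin{lemma}\label{L.freq}
There is $\gamma=C\ep\leq\frac12$ such that for $z\in\mc Q_3$ and $0<s'\leq s\leq20s_0$, we have $0<H(z,s)\leq1$ and
\begin{gather}
\label{F1}\tfrac13\leq N(z,s)\leq s\,\pd_s\log H(z,s)\leq3N(z,s),\\
\label{F2}N(z,s')\leq(s/s')^\gamma N(z,s),\\
\label{F3}N(z,s)-\log H(z,s)\leq CK(s_0/s)^{1/2}.
\end{gather}
Furthermore, if $s\leq s_0$ and $t_0-2s\leq t\leq t_0+s$, then
\begin{equation}\label{F4}
U(t,x_0,4s)\leq CH(z,20s).
\end{equation}
\end{lemma}

\begin{proof}
Note that $s\leq40s_0$ is as small as we wish in terms of $\ep$, since $K$ is large.

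\emph{Step 1: The conjugate equation.} By \eqref{Zq}, $L(\chi e^{-\rho/(8s)})$ is bounded, so $\phi$ inherits the regularity of $w$. With $S:=-L+\omega^2$, we compute
\begin{equation}\label{phieq}
\pd_s\phi=S\phi-s^{-1}\big[Z\cdot\nab\phi+\tfrac12(\dv Z)\phi\big]+\mc E,\qquad\mc E:=-e^{-\rho/(8s)}(\pd_t-L)(\chi w).
\end{equation}
By \eqref{weq},
\begin{equation}\label{Ebound}
|\mc E|\leq C\big[y^{-1/4}(|\nab\phi|+\omega|\phi|)+y^{-1/2}|\phi|\big]+\mc E_0,
\end{equation}
where $\mc E_0$ collects the terms with derivatives of $\chi$. These are supported in $\{\rho\geq2\ep^2\}$, so \eqref{smooth} gives
\[
\|\mc E_0\|^2\leq C_\ep s^{-2m}e^{-\ep^2/(2s)}\leq e^{-\ep^2/(4s)}.
\]
Also, \eqref{ibp} and \eqref{Zq} give $(\frac m2-C\ep)H\leq2\|Z\phi\|\|\nab\phi\|\leq(2+C\ep)sD$. As $m\geq2$, we obtain $N\geq\frac13$ whenever $H>0$.

\emph{Step 2: Differential inequalities.} Consider those $s\leq40s_0$ at which
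\begin{equation}\label{boot1}
H\geq e^{-\ep^2/(4s)}.
\end{equation}
By \eqref{ibp} and \eqref{phieq}, we have $\pd_sH=2D+2\langle\mc E,\phi\rangle$. By \eqref{hardy} and \eqref{Ebound}, we have $|\langle\mc E,\phi\rangle|\leq\frac14D+CH\leq\frac12D$. Thus \eqref{F1} holds at such $s$.

Next, put $\mc E':=\mc E-\frac1{2s}(\dv Z-\frac m2)\phi$. From \eqref{ibp}, \eqref{rellich}, and \eqref{Zq},
\[
\big\langle S\phi,\,Z\cdot\nab\phi+\tfrac m4\phi\big\rangle=\tfrac12\|\nab\phi\|^2-\tfrac12\|\omega\phi\|^2+O(\ep)D.
\]
The function $D$ is locally absolutely continuous, with $\pd_sD=2\langle S\phi,\pd_s\phi\rangle-\frac2s\|\omega\phi\|^2$. Therefore
\begin{align*}
\pd_sD&=2\|S\phi\|^2+2\langle S\phi,\mc E'\rangle-(1+O(\ep))D/s,\\
\pd_sH&=2D+2\langle\phi,\mc E'\rangle+O(\ep)H/s.
\end{align*}
Let $\tau^2:=D/H\geq1/(3s)$ and $\mc R:=S\phi-\tau^2\phi$, so that $\mc R\perp\phi$. Then
\begin{equation}\label{Nprime}
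\pd_sN=\frac{2s}H\big(\|\mc R\|^2+\langle\mc R,\mc E'\rangle\big)+O(\ep)\frac Ns\geq\frac sH\big(\|\mc R\|^2-\|\mc E'\|^2\big)-C\ep\frac Ns.
\end{equation}
Since $|\nab q|^2\leq Cq$,
\[
\langle-L\phi,\omega^2\phi\rangle=s^{-2}\int\big(q|\nab\phi|^2+\phi\nab q\cdot\nab\phi\big)\,d\mu\geq-Cs^{-2}H.
\]
Hence $\|L\phi\|^2+\|\omega^2\phi\|^2\leq\|S\phi\|^2+Cs^{-2}H\leq\|\mc R\|^2+C\tau^4H$. Now \eqref{lot} and \eqref{Ebound} give
\[
\|\mc E'\|^2\leq C\tau^{-3/2}\|\mc R\|^2+C(\tau^{5/2}+\ep^2s^{-2})H.
\]
We insert this into \eqref{Nprime} and note that $s^2\tau^{5/2}=s^{1/2}(sN)^{1/4}N$. This shows that
\begin{equation}\label{boot2}
s\,\pd_sN\geq-\gamma N\quad\text{for almost every $s$ at which \eqref{boot1} holds and $sN\leq1$.}
\end{equation}

\emph{Step 3: Completion of the proof.} Splitting the integral at $r=\ep$, we have
\begin{equation}\label{UH}
U(t_0-s,x_0,0.9s)\leq H(z,s)+e^{-\ep^2/(4s)}.
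\end{equation}
For $20s_0\leq s\leq40s_0$, the assumption \eqref{local} and Lemma \ref{L.gaffney} give
\[
e^{-5K}\leq U(t_*,x_0,s_0)\leq CU(t_0-s,x_0,0.9s).
\]
On this interval, $\ep^2/(4s)\geq K/(160\ep^2)>6K$. So $H\geq e^{-6K}$ there, and \eqref{boot1} holds. Since $H\leq1$, integrating \eqref{F1} yields some $s_1\in[20s_0,40s_0]$ with $N(z,s_1)\leq9K$.

Suppose that \eqref{boot1} and $sN\leq1$ hold throughout an interval $[s,s_1]$. Then \eqref{boot2} and \eqref{F1} give
\[
N(z,s)\leq9K(40s_0/s)^{1/2},\qquad-\log H(z,s)\leq60K(40s_0/s)^{1/2}.
\]
As $Ks_0=\ep^4$, it follows that $sN\leq360\ep^4$ and $-\log H\leq2400\ep^4/s$. These strictly improve both assumptions, which by continuity then hold on $(0,s_1]$. This proves \eqref{F1}--\eqref{F3}. Finally, Lemma \ref{L.gaffney} bounds $U(t,x_0,4s)$ by $CU(t_0-20s,x_0,18s)$, and \eqref{F4} follows from \eqref{UH} and \eqref{boot1}.
\end{proof}

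\begin{lemma}\label{L.centers}
Let $z=(t_0,x_0)$ and $z'=(t',x')$ lie in $\mc Q_3$, with $|t_0-t'|\leq s\leq s_0$. Then
\begin{equation}\label{Hcomp}
H(z',s)\leq Ce^{|x_0-x'|^2/s}H(z,20s).
\end{equation}
If $s\leq s_0/400$, then for some constant $C_1\geq1$,
\begin{equation}\label{Ncomp}
N(z',s)\leq C_1\big[N(z,8000s)+|x_0-x'|^2/s\big].
\end{equation}
\end{lemma}

\begin{proof}
We have $H(z',s)\leq U(t'-s,x',2s)\leq e^{|x_0-x'|^2/(8s)}U(t'-s,x_0,4s)$, so \eqref{Hcomp} follows from \eqref{F4}. Applying \eqref{Hcomp} in both directions, we get
\[
\log\frac{H(z',400s)}{H(z',20s)}\leq\log\frac{H(z,8000s)}{H(z,s)}+\frac{2|x_0-x'|^2}s+C.
\]
Now \eqref{F1} and \eqref{F2} give \eqref{Ncomp}.
\end{proof}

\subsection{Decay of the frequency}

We need a form of uniqueness for the Cauchy problem, with data on a thin layer. What matters is that the exponent $P$ below does not depend on the thickness of the layer.

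\begin{lemma}\label{L.cauchy}
There is $P=P(n)$ such that, for each $\de\in(0,1)$, the following holds when $K'$ is large depending on $\de$. Let $x_0\in\Ga$ and $R\leq r_0$, and let $I\subseteq(0,1]$ be an interval of length $R^2/K'$. Then no reduced solution satisfies, for all $t\in I$,
\begin{gather*}
\int_{B_R(x_0)}w(t)^2\,d\mu\geq e^{-K'},\qquad\int_{B_{6R}(x_0)}w(t)^2\,d\mu\leq e^{2K'},\\
\int_{B_{6R}(x_0)\cap\{y<\de R\}}w(t)^2\,d\mu\leq e^{-PK'}.
\end{gather*}
\end{lemma}

\begin{proof}
We use the classical estimate of \cite{FI} (see also \cite[Lemma 1.3]{FG}), on the ball $B_5$ and with the weight built from $25-|x|^2$. It provides a positive, strictly increasing function $\alpha$ on $[0,5]$ such that
\begin{equation}\label{classical}
\iint e^{-2\tau\alpha(|x|)}\big(\tau^3v^2+\tau|\nab v|^2\big)\,dx\,dt\leq C\iint e^{-2\tau\alpha(|x|)}|(\pd_t-\Delta)v|^2\,dx\,dt.
\end{equation}
Here $\tau$ is as in \eqref{weight}, with $\ell\leq1$ and $\la\geq\la_1(n)$, and $v\in H^1((0,\ell);L^2)\cap L^2((0,\ell);H^2)$ is supported in $\{1\leq|x|\leq4\}$.

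Suppose $w$ satisfies the three bounds. For $r_0$ small, $\Om$ has an exterior ball of radius $R$ at $x_0$. Rescale parabolically so that this ball becomes $B_1$, and so that the second half of $I$ becomes $(0,\ell)$, with $\ell=1/(2K')$. Let $\tilde w$ be the function $R^{n/2}y^{a/2}w$ in the new variables, so that $\tilde w^2\,dx$ corresponds to $w^2\,d\mu$. Where $y\geq\de R/4$, \eqref{weq} gives
\[
|(\pd_t-\Delta)\tilde w|\leq C_\de(|\nab\tilde w|+|\tilde w|).
\]

Apply \eqref{classical} to $v:=\chi_1(|x|)\chi_2(y/(\de R))\tilde w$. Here $\chi_1$ passes from $1$ to $0$ on $[3,4]$, and $\chi_2$ passes from $0$ to $1$ on $[\frac12,\frac34]$. Since $\tau\geq8\la K'$, the lower-order terms are absorbed for large $K'$. By Caccioppoli's inequality, the terms with derivatives of the cutoffs contribute at most
\[
C_\de\big(e^{-PK'}+e^{-16\la\alpha(3)K'+2K'}\big).
\]
Let $\bar\alpha:=\frac12[\alpha(2)+\alpha(3)]$. On an interval of length $c\ell$ around $\ell/2$, we have $\tau\alpha(2)\leq8\la\bar\alpha K'$. The image of $B_R(x_0)$ lies in $B_2$, so if $P\geq2$, the left-hand side of \eqref{classical} is at least $c\,e^{-16\la\bar\alpha K'-K'}$. Fix $\la\geq\la_1$ with $16\la[\alpha(3)-\bar\alpha]\geq4$, and set $P:=16\la\bar\alpha+2$. Then $c\leq2C_\de e^{-K'}$, which is false for large $K'$.
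\end{proof}

The next statement is our analogue of the hyperplane lemma of \cite{Log}.

\begin{lemma}\label{L.plane}
There is a constant $A\geq1$ with the following property. Let $\vartheta\in(0,1)$, let $J_1$ be large depending on $\vartheta$, and let $N_0$ be large depending on $\vartheta$ and $J_1$. Assume $J_1^\gamma\leq2$. Let $z=(t_0,x_0)\in\mc Q_3$ and $s\leq s_0$, and suppose
\[
\sN:=N(z,20s)\geq N_0,\qquad R:=A\sqrt{\sN s}.
\]
If the box $\{(t',x')\in\R\times\Ga:|t'-t_0|\leq s,\ |x'-x_0|\leq7R\}$ lies in $\mc Q_3$, then it contains a point $z'$ with $N(z',s/J_1)\leq\vartheta\sN$.
\end{lemma}

\begin{proof}
Suppose there is no such point. Put
\[
\mathsf H:=H(z,20s),\qquad I:=[t_0-s,t_0-\tfrac s2],\qquad K':=2A^2\sN,\qquad\de:=J_1^{-1/2}.
\]
Then $|I|=R^2/K'$, and $R\leq CA\ep^2$ by \eqref{F3}. We will show that $\mathsf H^{-1/2}w$ satisfies the three bounds of Lemma \ref{L.cauchy}, which is a contradiction. Let $t\in I$.

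First, \eqref{F4} gives $\int_{B_{6R}(x_0)}w(t)^2\,d\mu\leq Ce^{3A^2\sN}\mathsf H\leq e^{2K'}\mathsf H$.

Next, let $s':=t_0-t\in[\frac s2,s]$. By \eqref{F1} and \eqref{F2}, we have $H(z,s')\geq e^{-C_2\sN}\mathsf H$ for an absolute constant $C_2$. For $r\geq R$, we have $e^{-\rho/(4s')}\leq e^{-R^2/(8s)}e^{-r^2/(16s)}$. So, by \eqref{F4}, the region $\{r\geq R\}$ contributes at most $Ce^{-A^2\sN/8}\mathsf H$ to $H(z,s')$. Fixing $A^2:=8(C_2+1)$, we obtain
\[
\int_{B_R(x_0)}w(t)^2\,d\mu\geq\tfrac12e^{-C_2\sN}\mathsf H\geq e^{-K'}\mathsf H.
\]

Finally, let $x'\in\Ga\cap B_{7R}(x_0)$ and $z':=(t+s/J_1,x')$. By our supposition and \eqref{F2}, we have $N(z',\cdot)\geq\frac12\vartheta\sN$ on $[s/J_1,s]$. Thus \eqref{F1} and \eqref{Hcomp} give
\[
H(z',s/J_1)\leq J_1^{-\vartheta\sN/2}H(z',s)\leq CJ_1^{-\vartheta\sN/2}e^{49A^2\sN}\mathsf H.
\]
On $B_{2\de R}(x')$, the weight defining $H(z',s/J_1)$ is at least $e^{-2A^2\sN}$. The set $B_{6R}(x_0)\cap\{y<\de R\}$ is covered by $C_\de$ such balls. Hence the integral of $w(t)^2$ over this set is at most
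\[
C_\de J_1^{-\vartheta\sN/2}e^{51A^2\sN}\mathsf H\leq e^{-PK'}\mathsf H,
\]
provided $\frac12\vartheta\log J_1\geq(2P+52)A^2$ and $N_0$ is large.
\end{proof}

We turn this into a drop of the frequency in integral form. Define
\[
\mc B(z,s):=\big\{(t',x')\in\R\times\Ga:\ |t'-t_0|\leq s,\ |x'-x_0|\leq4A\sqrt{N(z,s)\,s}\big\}.
\]

\begin{lemma}\label{L.drop}
There are constants $J\geq4$, $N_0$, and $c>0$ such that the following holds when $J^\gamma\leq2$. If $s\leq s_0/J$, $N(z,s)\geq N_0$, and $\mc B(z,s)\subseteq\mc Q_3$, then
\[
\int_{\mc B(z,s)}\big[J^{2\gamma}N(z',Js)-N(z',s/J)\big]\,dz'\geq c\,N(z,s)\,|\mc B(z,s)|.
\]
The integrand is nonnegative on all of $\mc Q_3$.
\end{lemma}

\begin{proof}
The last claim is \eqref{F2}. Let $\sN:=N(z,s)$, $B:=64C_1A^2$, and $\vartheta:=1/(32C_1^2)$. Take $J_1\geq B$ and $N_0$ as in Lemma \ref{L.plane}, and put $J:=20\cdot8000J_1$.

For any $z'\in\mc B(z,s)$, the bounds \eqref{F2} and \eqref{Ncomp} give
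\[
\sN\leq2N(z,Bs)\leq2C_1N(z',8000Bs)+\tfrac12\sN\leq4C_1N(z',Js)+\tfrac12\sN.
\]
Hence $N(z',Js)\geq\sN/(8C_1)$.

On the other hand, Lemma \ref{L.plane}, applied with $s/20$ in place of $s$, gives a point $z_1=(t_1,x_1)$ with
\[
|t_1-t_0|\leq s/20,\qquad|x_1-x_0|\leq2A\sqrt{\sN s},\qquad N(z_1,8000s/J)\leq\vartheta\sN.
\]
Consider the points $z'$ with $|t'-t_1|\leq s/J$ and $|x'-x_1|^2\leq\vartheta\sN s/J$. They form a subset of $\mc B(z,s)$ of relative measure at least $c$. At these points, \eqref{Ncomp} gives $N(z',s/J)\leq2C_1\vartheta\sN=\sN/(16C_1)$, so the integrand is at least $\sN/(16C_1)$.
\end{proof}

\begin{proposition}\label{P.average}
One can fix $\ep$, and find $\nu,C>0$, such that
\[
\frac1{|\mc Q_2|}\int_{\mc Q_2}N(z,s)\,dz\leq C+CK(s/s_0)^\nu,\qquad0<s\leq s_0.
\]
\end{proposition}

\begin{proof}
By \eqref{F3}, there is $C_3$ such that $z\in\mc Q_\theta$, with $\theta\leq3$, implies $\mc B(z,s)\subseteq\mc Q_{\theta'}$, where $\theta'=\theta+C_3(s/s_0)^{1/4}$. Put
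\[
s_j:=J^{-2j}s_0,\qquad\theta_j:=2+2C_3J^{-j/2},\qquad\mc I_j:=\int_{\mc Q_{\theta_j}}N(z,s_j)\,dz,
\]
for $j\geq j_0$, where $j_0$ is the first index with $\theta_{j_0}\leq3$.

Fix $j$, and let $s:=s_j/J$. Consider the boxes $\mc B(z,s)$ with $z\in\mc Q_{\theta_{j+1}}$ and $N(z,s)\geq N_0$. They lie in $\mc Q_{\theta_j}$, and they all have the same length in time. Vitali's selection procedure gives disjoint boxes $\mc B(z_i,s)$ among them, such that each $\mc B(z,s)$ meets some $\mc B(z_i,s)$ of at least half its spatial radius. Then $N(z,s)\leq4N(z_i,s)$, and $z$ lies in the threefold enlargement of $\mc B(z_i,s)$. Therefore, by \eqref{F2} and Lemma \ref{L.drop},
\begin{align*}
\tfrac12\mc I_{j+1}\leq\int_{\mc Q_{\theta_{j+1}}}N(z,s)\,dz&\leq N_0|\mc Q_3|+C\sum_iN(z_i,s)|\mc B(z_i,s)|\\
&\leq N_0|\mc Q_3|+C_4\int_{\mc Q_{\theta_j}}\big[J^{2\gamma}N(z,s_j)-N(z,s_{j+1})\big]\,dz\\
&\leq N_0|\mc Q_3|+C_4\big(J^{2\gamma}\mc I_j-\mc I_{j+1}\big).
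\end{align*}
The constants $J$ and $C_4$ do not depend on $\ep$, while $\gamma=C\ep$. We now fix $\ep$ so small that $J^\gamma\leq2$ and $C_4J^{2\gamma}\leq C_4+\frac14$. Then
\[
\mc I_{j+1}\leq\frac{4C_4+1}{4C_4+2}\,\mc I_j+2N_0|\mc Q_3|.
\]
By \eqref{F3}, we have $\mc I_{j_0}\leq CK|\mc Q_3|$, so iteration gives the claim for $s=s_j$. Intermediate scales are covered by \eqref{F2}, and scales $s\geq s_{j_0}$ by \eqref{F3}.
\end{proof}

\subsection{Points of bounded frequency}

From now on, $\ep$ and $\varrho$ are fixed. Write
\[
\mc C(z,s):=(t_0-s,t_0-\tfrac s2)\times(\Ga\cap B_{\sqrt s}(x_0)).
\]

\begin{lemma}\label{L.compact}
Given $N_1,\eta>0$, there is $c_1>0$, independent of $K$, with the following property. If $z\in\mc Q_2$, $s\leq\min(s_0,c_1)$, and $N(z,20s)\leq N_1$, then
\[
\big|\big\{z'\in\mc C(z,s):\ w(z')^2<c_1H(z,20s)\big\}\big|\leq\eta|\mc C(z,s)|.
\]
\end{lemma}

\begin{proof}
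\emph{Step 1: Blow-up.} Otherwise, for each $i$ there is a counterexample with $c_1=1/i$. The coefficients, the solution, and $K,z,s$ may all depend on $i$. Rotate so that the inner normal at $x_0$ is $e_n$, and set
\[
w_i(t,x):=s^{m/4}H(z,20s)^{-1/2}\,w(t_0+st,x_0+\sqrt s\,x).
\]
The rescaled domains converge to $\R^n_+$. The rescaled distances $y_i$ converge locally in $C^1$ to $x_n$, and the functions $\rho/s$ converge to $|x|^2$.

By \eqref{F1}, we have $H(z,|t|s)\leq H(z,20s)$ for $-20<t<0$. Thus, by Lemma \ref{L.reg}, the $w_i$ are locally bounded in H\"older norm up to the boundary, and $y_i^{1/4}\nab w_i$ is locally bounded. A subsequence converges locally uniformly to a continuous function $w_\infty$ on $(-20,0)\times\overline{\R^n_+}$, of locally finite weighted energy. The coefficients in \eqref{weq} tend to zero under this scaling. Hence
\begin{equation}\label{model}
\pd_tw_\infty=x_n^{-a}\nab\cdot(x_n^a\nab w_\infty),\qquad\int_{\R^n_+}w_\infty(t)^2e^{-|x|^2/(4|t|)}x_n^a\,dx\leq1.
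\end{equation}
By the density of compactly supported functions, the equation holds weakly up to $\{x_n=0\}$.

By \eqref{F1} and \eqref{F2}, we have $H(z,s)\geq e^{-CN_1}H(z,20s)$. By \eqref{F4}, the part of $H(z,s)/H(z,20s)$ coming from $|x|\geq R$ in the new variables is at most $Ce^{-R^2/8}$. Therefore $w_\infty(-1)\not\equiv0$. On the other hand, the choice of the $w_i$ implies that $w_\infty$ vanishes on a subset of $[-1,-\frac12]\times\{x_n=0\}$ of positive measure.

\emph{Step 2: The model equation.} Consider the operator
\[
\mc L:=\Delta_\xi+\frac a{\xi_n}\pd_{\xi_n}-\frac12\,\xi\cdot\nab_\xi\quad\text{on}\quad\mc X:=L^2\big(\R^n_+,\ \xi_n^ae^{-|\xi|^2/4}\,d\xi\big).
\]
The products of Hermite polynomials in $\xi'$ with Laguerre polynomials in $\xi_n^2/4$ form an orthogonal basis of $\mc X$. Those of degree $j$ are eigenfunctions of $\mc L$, with eigenvalue $-j/2$. By \eqref{model}, the function $\tilde w(\varsigma,\xi):=w_\infty(-\varsigma^2,\varsigma\xi)$ satisfies
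\[
\varsigma\,\pd_\varsigma\tilde w=-2\mc L\tilde w,\qquad\|\tilde w(\varsigma)\|_{\mc X}^2\leq\varsigma^{-m},\qquad0<\varsigma\leq4.
\]
Test this equation against the basis elements, using radial cutoffs at infinity. We find
\[
\tilde w(\varsigma,\xi)=\sum_{j\geq0}\varsigma^jh_j(\xi),\qquad\mc Lh_j=-\tfrac j2h_j,\qquad\|h_j\|_{\mc X}\leq4^{-j},
\]
where each $h_j$ is a polynomial in $\xi'$ and $\xi_n^2$.

Each function $|t|^{j/2}h_j(x/\sqrt{|t|})$ solves the equation in \eqref{model}. Applying Lemma \ref{L.reg} to it in the half-space, for $-2<t<-\frac12$, gives $|h_j|\leq C2^j\|h_j\|_{\mc X}\leq C2^{-j}$, locally uniformly on $\overline{\R^n_+}$. So the expansion holds pointwise up to $\xi_n=0$, as a power series for $\varsigma<2$.

By Fubini's theorem, there is a set of $\xi'$ of positive measure for which $\tilde w(\cdot,\xi',0)$ has uncountably many zeros in $(0,1]$. All the $h_j(\xi',0)$ vanish for these $\xi'$, and hence for every $\xi'$. If some $h_j$ were nonzero, then its lowest-order term in $\xi_n$ would be $\xi_n^{2l}h(\xi')$, with $l\geq1$ and $h\neq0$. The coefficient of $\xi_n^{2l-2}$ in $(\mc L+\frac j2)h_j$ would then be $2l(2l-1+a)h\neq0$, which is impossible. Thus $w_\infty(-1)\equiv0$, contradicting Step 1.
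\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{T.remez}]
Let $\eta\in(0,1)$. We first work in the localized setting. Define $s$ by $20s=s_0K^{-1/\nu}$. By Proposition \ref{P.average}, the average of $N(z,20s)$ over $\mc Q_2$ is at most $C$. By \eqref{F1} and \eqref{F3}, the average of $-\log H(z,20s)\geq0$ is at most
\[
CK+C\int_{20s}^{s_0}\big[1+K(s'/s_0)^\nu\big]\frac{ds'}{s'}\leq CK.
\]
Thus, outside a subset of $\mc Q_2$ of measure at most $\eta|\mc Q_2|$,
\[
N(z,20s)\leq C/\eta,\qquad H(z,20s)\geq e^{-CK/\eta}.
\]
Take $c_1$ from Lemma \ref{L.compact}, with $N_1=C/\eta$, and let $K$ be so large that $s\leq c_1$. Let $\Sigma$ be the set of points in $\mc Q_1$ at which $w^2<c_1e^{-CK/\eta}$. By Fubini's theorem and Lemma \ref{L.compact},
\[
c\,s^{\frac{n+1}2}|\Sigma|\leq\int_{\mc Q_2}|\Sigma\cap\mc C(z,s)|\,dz\leq C\eta\,s^{\frac{n+1}2}|\mc Q_2|.
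\]
Hence, for $K$ large depending on $\eta$,
\begin{equation}\label{localremez}
\big|\big\{z\in\mc Q_1:\ w(z)^2<e^{-C_\eta K}\big\}\big|\leq C\eta s_0.
\end{equation}

Now assume \eqref{normal}. Cover $\Ga$ by finitely many balls $B_\varrho(x_*)$, with $x_*\in\Ga$, and fix one of them. Let $K:=A_\eta\Lambda$, with $A_\eta$ large, so that $s_0\leq|I|/A_\eta$. By Lemma \ref{L.times}, all $t_*\in I$ outside a set of measure $2\eta|I|$ satisfy \eqref{local} and lie at distance more than $100s_0$ from the ends of $I$. Choose a maximal $s_0$-separated family of such times. It has at most $|I|/s_0$ elements, and the intervals $[t_*-s_0,t_*+s_0]$ cover all such times. Summing \eqref{localremez} over this family, and then over the balls, we see that $w^2\geq e^{-C_\eta A_\eta\Lambda}$ outside a subset of $I\times\Ga$ of measure $C\eta|I|$. Since $C$ does not depend on $\eta$, the theorem follows.
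\end{proof}

\section{Boundary Observability}\label{S.obs}

We return to Problem (O). Recall that $u(T-t)=y^{a/2}g(t)$, and that $w=e^{-k}g$, with $k$ bounded for $t\leq2$.

\subsection{The Neumann trace}

\begin{proposition}\label{P.trace}
Let $u$ solve Problem (O). Then $\Ns u(T-t)=c_\si g(t)|_\Ga$ is continuous for $0<t\leq T$. If $\si<\frac14$, then it equals the boundary value of $y^{2\ka}\nab y\cdot\nab(y^{-\ka}u)$. If $u_T$ is supported in a compact set $S\subseteq\Om$, then
\begin{equation}\label{traceS}
\|\Ns u\|_{L^\infty((0,T)\times\Ga)}\leq Ce^{CT-c/T}\|u_T\|_{L^2(\Om)},
\end{equation}
with $C,c$ depending also on $S$.
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{L.reg}. The second follows from \eqref{smooth}, since
\[
y^{2\ka}\nab y\cdot\nab(y^{1-2\ka}g)=(1-2\ka)g+y\nab y\cdot\nab g\quad\text{near }\Ga.
\]
For the third, choose $\de>0$ with $y>2\de$ on $S$. Lemma \ref{L.gaffney}, applied to the set $\{y\leq\de\}$, gives $\int_{\{y\leq\de\}}w(t)^2\,d\mu\leq Ce^{-c/t}\|w(0)\|^2$ for $t\leq2$. Lemma \ref{L.reg}, with $r=c\sqrt t$, then gives $|g(t)|\leq Ce^{-c/t}\|g(0)\|$ on $\Ga$ for $t\leq1$. For $t\geq1$, use \eqref{energy} and \eqref{smooth}.
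\end{proof}

\subsection{Observability}

It remains to remove the hypothesis \eqref{normal}. This is usually done with a telescoping series at a density point, as in \cite{AEWZ}. We partition time according to the size of the solution instead, which makes no reference to the observation set.

\begin{proof}[Proof of Theorem \ref{T.obs}]
We may assume $\eta<1$. We first prove \eqref{obs} with $\|u(0)\|_{L^2(\Om)}$ in place of $\|u(0)\|_{\Hs}$.

Suppose $T\leq1$, and normalize so that $\|w(T)\|=1$. (If $w(T)=0$, there is nothing to prove.) Let $b:=1/(2C_\eta)$, with $C_\eta$ from Theorem \ref{T.remez}, and let $B\geq C_0/b$ be large. By Lemma \ref{L.gaffney}, the continuous function
\[
\Xi(t):=B/T+C_0(T-t)+\log\|w(t)\|^2
\]
is nonincreasing, with $\Xi(T)=B/T$. So $[0,T]$ is partitioned into the intervals
\[
I_j:=\{t:\ \Xi_j\leq\Xi(t)<\Xi_{j+1}\},\qquad\Xi_j:=(1+b)^jB/T,\qquad j\geq0.
\]
The oscillation of $\log\|w(t)\|^2$ on $I_j$ is at most $b\,\Xi_j+C_0\leq\Lambda_j:=2b\,\Xi_j$.

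If $|I_j|\geq1/\Lambda_j$, then Theorem \ref{T.remez} applies to a multiple of $w$. Outside a subset of $I_j\times\Ga$ of measure $\eta|I_j|$, it gives
\[
w^2\geq e^{-C_\eta\Lambda_j}\sup_{I_j}\|w\|^2\geq e^{-\Xi_j}\,e^{\Xi_j-B/T-C_0}=e^{-B/T-C_0}.
\]
The remaining intervals have total length at most
\[
\sum_{j\geq0}\frac1{\Lambda_j}=\frac{(1+b)T}{2b^2B}\leq\eta T,
\]
once $B$ is large depending on $\eta$. Now $|w|$ is comparable to $|\Ns u|$ on $\Ga$, and $\|w(T)\|$ is comparable to $\|u(0)\|_{L^2(\Om)}$. After renaming $\eta$, this proves the $L^2$-version for $T\leq1$.

If $T>1$, then divide $(0,T)$ into intervals of length between $\frac12$ and $1$. Apply the above on each of them, and use $\|u(0)\|_{L^2(\Om)}\leq Ce^{CT}\|u(t)\|_{L^2(\Om)}$.

Finally, let $\de:=\eta\min(T,1)$, and apply the $L^2$-version on $(\de,T)$. By \eqref{smooth}, we have $\|u(0)\|_{\Hs}\leq C\de^{-m}\|u(\de)\|_{L^2(\Om)}$. Renaming $\eta$ once more gives \eqref{obs}.
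\end{proof}

\begin{corollary}\label{C.obs}
If $E\subseteq(0,T)\times\Ga$ and $|E|\geq\eta T$, then every solution of Problem (O) satisfies
\[
\|u(0)\|_{\Hs}\leq e^{C(T+1/T)}\int_E|\Ns u|,\qquad C=C(\Om,\si,M,\eta).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{T.obs} with $\eta/2$, and integrate over the part of $E$ outside the exceptional set.
\end{proof}

\section{Boundary Controllability}\label{S.control}

In this section, Problem (O) is taken with $(X,V):=(-Y,\,W-\nab\cdot Y)$. We write $\mc P:=\pd_t+\Delta_\si+X\cdot\nab+V$, and $(\cdot,\cdot)$ denotes the pairing of $\Hs^*$ with $\Hs$.

\subsection{Weak solutions}\label{S.weak}

\begin{definition}\label{D.weak}
The \emph{weak solution} of Problem (C) is defined, for $0<t\leq T$, by
\begin{equation}\label{weak}
\int_\Om v(t)\,\varphi=(v_0,u(0))+\int_{(0,t)\times\Ga}f\,\Ns u.
\end{equation}
Here $\varphi$ ranges over the compactly supported functions in $L^2(\Om)$, and $u$ solves Problem (O) on $(0,t)$ with $u(t)=\varphi$.
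\end{definition}

By \eqref{smooth} and \eqref{traceS}, this determines a unique $v(t)\in L^2_{\rm loc}(\Om)$, locally bounded for $t\in(0,T]$. Let $F$ be bounded, with compact support in $(0,T)\times\Om$, and let $u$ be the finite energy solution of $\mc Pu=F$, $u(T)=0$. Duhamel's formula turns \eqref{weak} into
\begin{equation}\label{transp}
-\int_{(0,T)\times\Om}Fv=(v_0,u(0))+\int_{(0,T)\times\Ga}f\,\Ns u.
\end{equation}
Up to the sign convention for the boundary term, this is the identity that defines weak solutions in \cite{ESV}. The next statement shows that the definition has the intended meaning for every $\si\leq\frac14$.

\begin{proposition}\label{P.weak}
The weak solution satisfies \eqref{eq0} in the sense of distributions. Moreover, $\mc D_\si v=f$, in the sense that for all $\zeta\in C_c^\infty((0,T)\times\R^n)$,
\[
\lim_{\de\searrow0}\frac1\de\int_{(0,T)\times\{\de<y<2\de\}}\frac{v\,\zeta}{y^{1-\ka}\Theta(y)}=\int_{(0,T)\times\Ga}f\zeta.
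\]
\end{proposition}

\begin{proof}
The first claim is \eqref{transp} for $u\in C_c^\infty((0,T)\times\Om)$. For the second, let
\[
\chi_\de(y):=\frac1\de\int_\de^{2\de}\min\Big(1,\frac{\Theta(y)}{\Theta(r)}\Big)\,dr,\qquad F_\de:=-\frac{\zeta\,\mathbf 1_{\{\de<y<2\de\}}}{\de\,y^{1-\ka}\Theta(y)}.
\]
By \eqref{Theta}, we have $(y^a\chi_\de')'=-c_\si(\de\Theta)^{-1}\mathbf 1_{\{\de<y<2\de\}}$. Hence
\[
\mc P(y^{a/2}\zeta\chi_\de)=c_\si F_\de+y^{a/2}G_\de,\qquad y|G_\de|\leq C_\zeta\big(\chi_\de+y|\chi_\de'|\big).
\]
The last expression is uniformly bounded, and it tends to zero pointwise in $\Om$.

The solution of $\mc Pu_\de=F_\de$, $u_\de(T)=0$, is $u_\de=c_\si^{-1}y^{a/2}(\zeta\chi_\de+g_\de)$. Here, after time reversal, $g_\de$ solves \eqref{geq} with source $G_\de$ and zero initial data. By \eqref{energy}, $g_\de(t)\to0$ in $L^2_\mu$, uniformly in $t$. By Lemma \ref{L.reg} and interior estimates, $g_\de$ is uniformly H\"older continuous, and $g_\de(0)$ is bounded in $H^1_\mu$. Therefore $\Ns u_\de\to\zeta$ uniformly, and $u_\de(0)\to0$ weakly in $\Hs$. Now pass to the limit in \eqref{transp}.
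\end{proof}

\subsection{Null controllability}

\begin{proof}[Proof of Theorem \ref{T.control}]
Consider the subspace of $L^1(E)$ formed by the integrable traces $\Ns u|_E$ of solutions of Problem (O). By Corollary \ref{C.obs}, the linear functional
\[
\Ns u|_E\mapsto-(v_0,u(0))
\]
is well-defined on this subspace, with norm at most $e^{C(T+1/T)}\|v_0\|_{\Hs^*}$. By the Hahn--Banach theorem, it is represented by some $f\in L^\infty(E)$ obeying the same bound. Extend $f$ by zero. Then \eqref{weak} gives $v(T)=0$.

For optimality, fix $v_0\in C_c^\infty(\Om)$ with $\|v_0\|_{L^2(\Om)}=1$, and let $u$ solve Problem (O) with $u_T=v_0$. Testing the equation against $v_0$ and using \eqref{energy}, we get $\int_\Om u(0)v_0\geq1-C\sqrt T\geq\frac12$ for small $T$. If $f\in L^1((0,T)\times\Ga)$ is any null control for $v_0$, then \eqref{weak} and \eqref{traceS} give
\[
\tfrac12\leq\int_{(0,T)\times\Ga}|f||\Ns u|\leq Ce^{-c/T}\|f\|_{L^1((0,T)\times\Ga)}.
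\]
Thus $\|f\|_{L^\infty}\geq e^{c/(2T)}$ for all small $T$.
\end{proof}

\end{document}
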